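\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs}
\usepackage[paper=a4paper,left=25mm,right=25mm,top=25mm,bottom=35mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\La}{\mathfrak{L}^{\alpha}_{\nu}}
\newcommand{\calC}{\mathscr{C}}
\newcommand{\Cov}{\operatorname{Cov}}
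\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\begin{center}
\begin{huge}
Quenched homogenization of fractional Kolmogorov equations with strong random drift\\
\end{huge}
\vspace{1cm}
\hrule
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
We study backward fractional Kolmogorov equations whose drift is a time-independent random field, built locally from independent variables. The drift can be a Besov distribution and can be arbitrarily strong. It need not be symmetric, divergence-free or a gradient. For every $\alpha\in(1,2)$ in dimension $d\ge3$, and for $\alpha<4/3$ in dimension two, we prove that up to time $T$ the associated $\alpha$-stable SDE stays within distance $T^{1/2+\eps}$ of its driving noise plus a deterministic linear motion. This gives a quenched invariance principle, and homogenization of the Kolmogorov equation with an algebraic rate. For a class of noises with finite variance in $d\ge4$ we obtain a quenched invariance principle with a non-degenerate Brownian limit. The proof needs neither a small parameter nor an invariant measure. It rests on a concentration estimate for the resolvent, which we derive from a decision tree inequality.
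\vspace{0.5cm}
\hrule
\vspace{1cm}

\section{Introduction}

Kolmogorov equations with random coefficients describe the motion of a particle in a disordered medium. Much of their theory for distributional drifts was developed with such media in mind. On bounded time intervals these equations are well understood: see \cite{DD,CC} for Brownian noise, \cite{ABM,KP22} for stable noise, and the work \cite{KP23} of Kremp and Perkowski for singular data. The estimates in these works deteriorate with the time horizon and give no information on large scales. Here we determine the large scale behaviour of
\begin{equation}\label{eq:intro}
\big(\partial_t-\La+V\cdot\nabla\big)u=0,\qquad\qquad dX_t=V(X_t)\,dt+dL_t,
\end{equation}
where $L$ is a symmetric $\alpha$-stable process in $\R^d$ with generator $-\La$ and $V$ is a time-independent random drift.

For periodic $V$ the process on the torus is exponentially ergodic, and homogenization is known \cite{Fr,KPper}. For random $V$ this compactness is lost. The classical theory then relies on a structure that provides an invariant measure for the environment seen from the particle: the dynamics is reversible, balanced or divergence-free, cf.~\cite{KLO}. The results for stable-like noise that we know of are of this kind. They concern random conductances \cite{CKW}, balanced environments \cite{CCKW} and divergence-free drifts \cite{CY,CWY}.

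Little is known without such a structure. For nearest neighbour walks and Brownian noise, Bricmont and Kupiainen \cite{BK} and Sznitman and Zeitouni \cite{SZ} proved invariance principles in $d\ge3$ by renormalization, for \emph{small} isotropic perturbations. Other results assume ballisticity \cite{Sz}, or that several coordinates perform a free random walk \cite{BSZ}. Removing such assumptions is a long-standing problem, cf.~the survey \cite{Ze}. For stable noise, Fogedby \cite{Fo} predicted by a perturbative computation that a weak drift with short range correlations does not change the large scale behaviour if $d>2\alpha-2$. We are not aware of a proof in $d\ge2$, even for weak drift.

We show that for stable noise no smallness is needed. Let
\begin{equation}\label{eq:dim}
d>\tfrac32\,\alpha ,
\end{equation}
which holds for all $\alpha\in(1,2)$ if $d\ge3$. Let $V$ be a local function of i.i.d.~variables, with Besov regularity $\beta>(1-\alpha)/2$ and with all moments finite. We prove in Theorem~\ref{thm:main} that there is a deterministic $v\in\R^d$ such that
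\[
\sup_{t\le T}|X_t-X_0-L_t-vt|\le T^{1/2+\eps}
\]
outside an event whose probability decays faster than any power of $T$. Thus the drift, however strong, produces only fluctuations of essentially central limit order. Since $L_T$ has size $T^{1/\alpha}\gg T^{1/2}$, a quenched stable invariance principle follows, as does homogenization of the Kolmogorov equation. In particular there is no strong disorder phase in three dimensions.

The method uses only the tail of the jump measure, and it allows $\alpha>2$. Let $d\ge4$, and add to a Brownian motion jumps of arbitrarily small intensity with a tail index $\alpha\in(2,\frac{2d+4}{5})$. In Theorem~\ref{thm:clt} we prove a quenched invariance principle with a non-degenerate \emph{Brownian} limit for every bounded Lipschitz drift that is a local function of i.i.d.~variables.

The idea is as follows. Start the particle uniformly in a cube of side $R$, and let $g(\omega)$ be the quenched mean of an additive functional over a time $n$. Suppose that the functional fluctuates by $\sigma$. The particle is an algorithm that explores the environment, and it reveals a given site with probability at most $nR^{-d}$. On the other hand, the influences of all sites on $g$ sum to at most $\sqrt n\,\sigma$, because a change of the environment can be compared with a martingale increment of the particle. Neither bound involves any smallness. The inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS} multiplies them, and shows that $g$ has variance at most $n^{3/2}R^{-d}\sigma^2$. A jump of size $R$ randomizes the position of the particle, wherever it is, and such a jump occurs well before time $n$ if $R\ll n^{1/\alpha}$. Under \eqref{eq:dim} the quenched mean therefore fluctuates less than $\sigma$ by a power of $n$. This improves the bound on $\sigma$, and we iterate. The argument allows the past and the future of the path to intersect, as one expects for $d\le2\alpha$.

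Several ingredients are borrowed. Estimating correctors through their sensitivity to the environment goes back to \cite{GO}, and soft gradient bounds along the path were used in \cite{BDKY}. We pass from a covariance inequality to higher moments in the spirit of \cite{Ch}. The dyadic martingale decomposition is that of \cite{MW,PUW}, and the bookkeeping of self-improving bounds follows \cite{EKY}. To our knowledge, their combination with \cite{OSSS} is new. The argument does not cover purely Brownian noise, nor the case $d=2$, $\alpha\ge4/3$.

In Section~\ref{sec:prelim} we state the assumptions and three auxiliary lemmas. Section~\ref{sec:conc} contains the influence and concentration estimates, which lead to a quantitative ergodic theorem. In Section~\ref{sec:hom} we deduce the homogenization results.

\section{Preliminaries}\label{sec:prelim}

We write $\langle y\rangle=1+|y|$, and $B(x,r)$ for closed balls. The Besov--H\"older space of regularity $\beta$ is denoted by $\calC^\beta$ as in \cite{KP23}, with norm $\|\cdot\|_\beta$.

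\begin{assumption}[Noise]\label{ass:noise}
Let $\alpha>1$ satisfy \eqref{eq:dim}. We assume that $L_t=L^0_t+\sum_{k\ge1}J_k\1_{S_k\le t}$ with independent ingredients. The process $L^0$ is a symmetric L\'evy process with bounded jumps, which may have a Brownian part. The $S_k$ are the jump times of a Poisson process of rate $\vartheta>0$. The $J_k$ are i.i.d.~with a symmetric density $j$ such that
\[
c\langle y\rangle^{-d-\alpha}\le j(y)\le C\langle y\rangle^{-d-\alpha},\qquad y\in\R^d .
\]
\end{assumption}

By the \emph{stable case} we mean that $\alpha\in(1,2)$ satisfies \eqref{eq:dim} and that $L$ is symmetric and $\alpha$-stable, with a spectral measure $\nu$ whose density on the sphere is bounded above and below. Then Assumption~\ref{ass:noise} holds, with $\vartheta j$ the minimum of $1$ and the L\'evy density. The semigroup $(P_t)$ of $L$ and the product satisfy, for $t\in(0,1]$ and $\beta<0<\beta+s$,
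\begin{equation}\label{eq:besov}
\|P_t\varphi\|_{s}\le Ct^{\frac{\beta-s}{\alpha}}\|\varphi\|_\beta,\qquad
\|P_t\varphi\|_\infty\le Ct^{\frac\beta\alpha}\|\varphi\|_\beta,\qquad
\|\varphi\psi\|_\beta\le C\|\varphi\|_\beta\|\psi\|_s .
\end{equation}
The first and third bounds are \cite[Lemma 2.5 and (2.3)]{KP23}. The second follows from that lemma by splitting the Littlewood--Paley sum at frequency $t^{-1/\alpha}$.

The environment $\omega=(\omega_y)_{y\in\Z^d}$ is a family of i.i.d.~variables in a standard Borel space. Its law is $\PP$, and $(\mathsf T_z\omega)_y=\omega_{y+z}$. A \emph{field} is a measurable function $F(\omega,x)$, $x\in\R^d$, with $F(\omega,x+z)=F(\mathsf T_z\omega,x)$ for $z\in\Z^d$. It is \emph{$M$-local} if $F(\omega,x)$ depends only on the $\omega_y$ with $|y-x|\le M$. We usually omit $\omega$.

If $V$ is a field such that $V(\omega,\cdot)$ is bounded and Lipschitz for every $\omega$, we solve
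\[
X_t=x+D_t+L_t,\qquad D_t=\int_0^tV(X_s)\,ds,
\]
pathwise. The quenched law is $P^\omega_x$, and the annealed law is $\bP_x=\PP(d\omega)P^\omega_x$. The expectations are $E^\omega_x$ and $\bE_x$. Fix constants $c_p\ge1$, $p\ge1$.

\begin{definition}[Admissible drift]
Let $M\ge2$. A field $V$ as above is \emph{$M$-admissible} if it is $M$-local and $\|\sup_{t\le1}|D_t|\|_{L^p(P^\omega_x)}\le c_pM$ for all $p,\omega,x$.
\end{definition}

Our estimates will depend on an admissible drift only polynomially through $M$. This is how we reach the following drifts, which are neither functions nor bounded in $\omega$.

\begin{assumption}[Random Besov drift]\label{ass:drift}
We are in the stable case, $\beta\in(\frac{1-\alpha}{2},0)$, and
\[
V=\sum_{z\in\Z^d}\phi_z(\cdot-z),\qquad \phi_z=\phi(\mathsf T_z\omega).
\]
Here $\phi(\omega)\in(\calC^\beta)^d$ is supported in $B(0,\ell_0)$ and depends measurably on $(\omega_y)_{|y|\le\ell_0}$, for some fixed $\ell_0$. Moreover $\EE\|\phi\|_\beta^p<\infty$ for all $p$.
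\end{assumption}

Examples are random checkerboards, Poisson shot noise, and Gaussian fields $K*\xi$, where $\xi$ is a vector-valued white noise and $K$ is a compactly supported kernel with $|\hat K(k)|\le C\langle k\rangle^{-d/2-\beta'}$ for some $\beta'>\beta$. The amplitude is arbitrary.

The next three lemmas are proved in Appendix~\ref{app}. The first two construct the process under Assumption~\ref{ass:drift}. Let $V^A$ be the sum of those $\phi_z(\cdot-z)$ for which $\|\phi_z\|_\beta\le A$. Let $V^{A,\delta}$ be its convolution with a smooth mollifier supported in $B(0,\delta)$, $\delta\le1$.

\begin{lemma}[A priori bound]\label{lem:apriori}
In the stable case, let $\beta\in(\frac{1-\alpha}2,0)$. There are constants $K$ and $(c_p)$ such that every deterministic $V\in C_b^\infty$ with $\|V\|_\beta\le A$, $A\ge1$, satisfies $\|\sup_{t\le1}|D_t|\|_{L^p}\le c_pA^K$ for all $p$ and all starting points.
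\end{lemma}

\begin{lemma}[Construction of the process]\label{lem:constr}
Under Assumption~\ref{ass:drift}, the drift $V^{A,\delta}$ is $CA^K$-admissible, uniformly in $\delta$. As $\delta\to0$, the quenched laws of $(X,D)$ converge weakly to a law $P^{A,\omega}_x$ under which $X$ solves the martingale problem of \cite{KP22} for $V^A$. As $A\to\infty$ along powers of two, $P^{A,\omega}_x$ converges almost surely, in total variation on bounded time intervals, to a law $P^\omega_x$. For all $m$ and $T\ge1$,
\begin{equation}\label{eq:tv}
\EE\big\|P^{A,\omega}_x-P^\omega_x\big\|_{\mathrm{TV},[0,T]}\le C_mTA^{-m}.
\end{equation}
Under $P^\omega_x$ we have $X=x+D+L$, where $D$ is continuous and $L$ is the stable process.
\end{lemma}

The third lemma is the two-function form of the inequality from \cite{OSSS}. An \emph{exploration} uses a random variable $\zeta$, independent of $\omega$, to reveal finitely many distinct sites $y_1,\dots,y_\tau$. Whether it continues after $i-1$ sites, and which site comes next, is a measurable function of $\zeta,\omega_{y_1},\dots,\omega_{y_{i-1}}$. Let $\tilde\omega$ be an independent copy of $\omega$, and let $\omega^y$ be $\omega$ with $\omega_y$ replaced by $\tilde\omega_y$.

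\begin{lemma}[OSSS inequality]\label{lem:osss}
Let $\delta_y$ be the probability that an exploration reveals $y$. Let $Z$ be a bounded function of $\zeta$ and the revealed values, and let $\Phi$ be a bounded function of $\omega$. Then
\[
|\Cov(Z,\Phi)|\le\|Z\|_\infty\sum_{y\in\Z^d}\delta_y\,\EE|\Phi(\omega^y)-\Phi(\omega)| .
\]
\end{lemma}

\section{Influence and concentration estimates for the resolvent}\label{sec:conc}

In this section Assumption~\ref{ass:noise} holds and $V$ is $M$-admissible. We write
\[
a\lesssim b\quad\text{if}\quad a\le CM^Cb,
\]
and $a\asymp b$ if $a\lesssim b\lesssim a$. The constant $C$ may depend on $d$, the noise, $(c_p)$ and on exponents such as $p,\eps,m,K$, but on nothing else.

We observe the process at the times $S_k$. Put $S_0=0$,
\[
Y_k=X_{S_k},\qquad r_k=\sup_{S_k\le t<S_{k+1}}|X_t-Y_k| .
\]
The Markov property at integer times and the exponential tail of $S_1$ give
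\begin{equation}\label{eq:moments}
\|r_0\|_{L^p(P^\omega_x)}+\big\|\sup\nolimits_{t\le S_1}|D_t|\big\|_{L^p(P^\omega_x)}\lesssim1\qquad\text{for all }p,\omega,x .
\end{equation}
Under $P^\omega_x$, the sequence $(Y_k)$ is a Markov chain with transition density $q(x,y)=E^\omega_x\,j(y-X_{S_1-})$. The ratio of $j(y-z)$ and $j(y-x)$, in either order, is at most $C\langle z-x\rangle^{d+\alpha}$. So \eqref{eq:moments} implies
\begin{equation}\label{eq:ell}
q(x,y)\asymp j(y-x).
\end{equation}
As $\alpha>1$, Wald's identity bounds the expected diameter of the path up to time $S_\tau$ by $CM^CE^\omega_x\tau$, for every stopping time $\tau$ of the chain.

For $n\ge2$ put $\lambda=1/n$, and let $N$ be independent of everything else with $P(N\ge k)=(1-\lambda)^k$, $k\ge0$. The resolvent is
\[
G_\lambda f(x)=\sum_{k\ge0}(1-\lambda)^kq^kf(x)=E^\omega_x\sum_{k\le N}f(Y_k),\qquad G_\lambda f=f+(1-\lambda)qG_\lambda f .
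\]

For a random variable $Z$ and a number $B>0$, which may depend on $n$ and further parameters, we write
\[
Z\prec B\quad\text{if}\quad\|Z\|_{L^p}\lesssim n^\eps B\ \text{ for all }p<\infty,\ \eps>0,
\]
uniformly in all parameters. For a function $F(\omega,x)$ we write $F\prec B$ if $|F|\le F^*$ on $[0,1)^d$ for some random variable $F^*(\omega)\prec B$. The maximum of $n^K$ variables, each of which is $\prec B$, is again $\prec B$. Therefore such bounds also hold at points chosen by the particle.

\begin{lemma}[Random points]\label{lem:transfer}
Let $F\prec B$ be a field with $\sup|F|\lesssim n^KB$. Let $\Xi$ be a random point with $E^\omega_x|\Xi-x|\lesssim n^K$ for all $\omega,x$. Then $F(\Xi)\prec B$ under $\bP_x$, and the function $x\mapsto E^\omega_x|F(\Xi)|$ is $\prec B$.
\end{lemma}

\begin{proof}
Given $p$, put $\rho=n^{K(p+1)}$, and let $F_\rho$ be the maximum of $F^*\circ\mathsf T_z$ over $|z|\le\rho+2\sqrt d$. Then $F_\rho\prec B$. For $x\in[0,1)^d$ we have $|F(\Xi)|\le F_\rho+\sup|F|\,\1_{|\Xi-x|>\rho}$, and $P^\omega_x(|\Xi-x|>\rho)\lesssim n^{-Kp}$. Both claims follow.
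\end{proof}

The next lemma bounds additive functionals in terms of their quenched means.

\begin{lemma}[Fluctuations]\label{lem:fluct}
Let $F$ be a field with $\sup|F|\lesssim1$, and put $h_m=\sum_{i<m}q^iF$.
\begin{enumerate}
\item[(i)] If $h_m\prec B_m$ for dyadic $m\le n$, with $B_m\ge n^{-K}$, then under $\bP_x$
\[
\max_{k\le n}\Big|\sum_{i<k}F(Y_i)\Big|\prec\sum_{m\le n\text{ dyadic}}\sqrt{n/m}\;B_m .
\]
\item[(ii)] If $G_\lambda F\prec n^\kappa$ for all $n\ge2$, where $\kappa\in[0,1]$, then $h_m\prec m^\kappa$ for $m\le n$, and the maximum in (i) is $\prec n^{\kappa\vee\frac12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider a block of $2^r$ consecutive indices starting at $a\le n$. For $m=2^i\le2^r$ put $T_i=\sum_{l<2^r/m}h_m(Y_{a+lm})$. Then $T_0$ is the sum of $F(Y_k)$ over the block, and $T_r=h_{2^r}(Y_a)$. Since $h_{2m}=h_m+q^mh_m$,
\[
T_i-T_{i+1}=\sum_{l<2^r/(2m)}\big[h_m(Y_{a+(2l+1)m})-q^mh_m(Y_{a+2lm})\big].
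\]
These are martingale differences, and each is $\prec B_m$ by Lemma~\ref{lem:transfer}. Burkholder's inequality gives $T_i-T_{i+1}\prec\sqrt{n/m}\,B_m$. Every initial segment of $\{0,\dots,n\}$ is a union of $O(\log n)$ such blocks, and there are at most $n$ segments.

(ii) Let $\mu=1/(2m)$ and $\chi=G_\mu F$. Then $F=\chi-q\chi+\mu q\chi$, so $h_m=\chi-q^m\chi+\mu\sum_{i=1}^mq^i\chi$. This is $\prec m^\kappa$ by Lemma~\ref{lem:transfer}. Now apply (i).
\end{proof}

We come to the influence bound. It holds for every environment. The trivial bound for its left-hand side is larger by a factor $\sqrt n$.

\begin{lemma}[Influence estimate]\label{lem:infl}
Let $f$ be an $M$-local field with $|f|\le2$, and let $\pi$ be a probability measure on $\R^d$. Put $Z=\sum_{k\le N}f(Y_k)$ and $g(\omega)=E^\omega_\pi Z$. Then for all $\omega$ and $\tilde\omega$,
\[
\sum_{y\in\Z^d}|g(\omega^y)-g(\omega)|\lesssim n+\sqrt n\,\big(E^\omega_\pi Z^2\big)^{1/2}.
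\]
\end{lemma}

\begin{proof}
Let $\chi=G_\lambda f$ in the environment $\omega$. Fix $y$, and denote objects in the environment $\omega^y$ by a prime. The fields $V$ and $f$ are unchanged outside $U=B(y,M)$. With the same noise, the paths $X$ and $X'$ therefore agree up to and including their entrance time into $U$. Call step $k$ \emph{marked} if $X_t\in U$ for some $t\in[S_k,S_{k+1})$. The probability $w_y(x)$ that step $0$ is marked, when starting from $x$, is the same in both environments.

\emph{Step 1: a single site.} Suppose that a step enters $U$ at the point $z$. By the strong Markov property at the entrance time, the step ends with density $q(z,\cdot)$, respectively $q'(z,\cdot)$. By \eqref{eq:ell},
\begin{equation}\label{eq:landing}
q(z,\cdot)\asymp q'(z,\cdot)\asymp j(\cdot-y)\qquad\text{for all }z\in U .
\end{equation}
Unmarked steps contribute equally to $q\chi$ and $q'\chi$. Marked steps have the same total mass in both, so we may subtract a constant from $\chi$. Hence
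\[
|(q'-q)\chi(x)|\lesssim w_y(x)\,o(y),\qquad o(y):=\inf_{c\in\R}\int j(z-y)\,|\chi(z)-c|\,dz .
\]
Also $|f'-f|\le4\cdot\1_U\le4w_y$. The resolvent identity $\chi'-\chi=G'_\lambda[f'-f+(1-\lambda)(q'-q)\chi]$ gives
\begin{equation}\label{eq:onesite}
|g(\omega^y)-g(\omega)|\lesssim\mathcal N_y'\,\big(1+o(y)\big),
\end{equation}
where $\mathcal N'_y=\int G'_\lambda w_y\,d\pi$ is the expected number of marked steps $k\le N$ in the environment $\omega^y$.

\emph{Step 2: $\mathcal N'_y\asymp\mathcal N_y$.} Let $\psi(z)$ be the probability, starting from $z$, that no step $k\le N$ is marked. It is the same in both environments, and so is $h=1-\int\psi\,d\pi$. Condition on the event that $k\le N$ and step $k$ enters $U$ at $z$, and on the past up to that time. Then $k$ is the last marked step up to $N$ with probability $\lambda+(1-\lambda)q\psi(z)$. By \eqref{eq:landing} this is comparable to
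\[
a=\lambda+(1-\lambda)\int j(z'-y)\psi(z')\,dz'>0 .
\]
Summing over $k$ gives $h\asymp a\mathcal N_y$. The same argument gives $h\asymp a\mathcal N'_y$.

\emph{Step 3: summation.} Put $\Gamma=q(\chi^2)-(q\chi)^2$. By \eqref{eq:moments} we have $w_y(x)\lesssim\langle x-y\rangle^{-m}$ for every $m$. By \eqref{eq:ell} and the Cauchy--Schwarz inequality, $o(y)\lesssim\langle x-y\rangle^{d+\alpha}\Gamma(x)^{1/2}$. So \eqref{eq:onesite} and Step 2 yield
\begin{align*}
\sum_y|g(\omega^y)-g(\omega)|&\lesssim E^\omega_\pi\sum_{k\le N}\sum_yw_y(Y_k)\big(1+o(y)\big)\\
&\lesssim E^\omega_\pi\sum_{k\le N}\big(1+\Gamma(Y_k)^{1/2}\big)\le n+\sqrt n\,\Big(E^\omega_\pi\sum_{k\le N}\Gamma(Y_k)\Big)^{1/2}.
\end{align*}
Finally, consider the quenched martingale
\[
E^\omega_\pi[Z\mid Y_0,\dots,Y_k,\,(N+1)\wedge(k+1)]=\sum_{i<k,\ i\le N}f(Y_i)+\1_{N\ge k}\,\chi(Y_k).
\]
On $\{N\ge k\}$ its next increment has conditional variance at least $(1-\lambda)\Gamma(Y_k)$. Hence $E^\omega_\pi\sum_{k\le N}\Gamma(Y_k)\le2E^\omega_\pi Z^2$.
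\end{proof}

\begin{proposition}[Concentration]\label{prop:conc}
Let $f$ be an $M$-local field with $|f|\le2$. Suppose that $G_\lambda f\prec n^\kappa$ for all $n\ge2$, where $\kappa\in[0,1]$. For $R\in\N$ put
\[
g(z)=R^{-d}\int_{z+[0,R)^d}G_\lambda f(x)\,dx,\qquad a_\lambda=\int_{[0,1)^d}\EE\,G_\lambda f(x)\,dx .
\]
Then $g-a_\lambda\prec1+n^{\frac34}R^{-\frac d2}\,n^{\kappa\vee\frac12}$.
\end{proposition}

\begin{proof}
Fix $z$, and let $\pi$ be uniform on $z+[0,R)^d$. Since $\EE G_\lambda f$ is periodic, $\EE g(z)=a_\lambda$. Put $\bar g=g(z)-a_\lambda$ and $\sigma=n^{\kappa\vee\frac12}$. We have $g(z)=E^\omega_\pi Z$ with $Z=\sum_{k\le N}f(Y_k)$. By Lemma~\ref{lem:fluct}(ii) and the geometric tail of $N$, we have $Z\prec\sigma$ under $\bP_\pi$.

\emph{The exploration.} Let $\zeta=(X_0,L^0,(S_k),(J_k),N)$. Given the revealed sites, put a fixed value at all other sites and solve the SDE up to time $S_N$. If the path stays at distance greater than $M$ from all unrevealed sites, stop. It is then the true path, and $Z$ is determined. Otherwise reveal the unrevealed site $y$ whose ball $B(y,M)$ is entered first, breaking ties in a fixed order. Up to that entrance time the path is the true one. So we only reveal sites in the set $\mathcal R$ of lattice points within distance $M$ of $\{X_t:t\le S_N\}$. By \eqref{eq:moments},
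\[
\bE_x|\mathcal R|\le C\,\bE_x\sum_{k\le N}(M+r_k)^d\lesssim n .
\]
Translation invariance gives
\begin{equation}\label{eq:reveal}
\delta_y\le R^{-d}\int_{\R^d}\bP_x(y\in\mathcal R)\,dx=R^{-d}\int_{[0,1)^d}\bE_x|\mathcal R|\,dx\lesssim nR^{-d}.
\end{equation}

\emph{The moments.} Let $p\ge4$ be even and $\Phi=\bar g^{\,p-1}$. Then $|\Phi|\le(4n)^{p-1}$ and $\EE\bar g^{\,p}=\Cov(Z,\Phi)$. Put $\hat Z=Z\1_{|Z|\le n^\eps\sigma}$. Since $Z\prec\sigma$, Markov's inequality with a high moment gives $\bE_\pi|Z-\hat Z|\lesssim n^{-p}$, so that $|\Cov(Z-\hat Z,\Phi)|\lesssim1$. The pair $(\omega,\omega^y)$ is exchangeable, and therefore
\[
\EE|\Phi(\omega^y)-\Phi(\omega)|\le2p\,\EE\big[|\bar g(\omega)|^{p-2}\,|\bar g(\omega^y)-\bar g(\omega)|\big].
\]
We apply Lemma~\ref{lem:osss} to $\hat Z$, and then use \eqref{eq:reveal}, Lemma~\ref{lem:infl} and H\"older's inequality. Since $\sigma\ge\sqrt n$,
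\begin{align*}
\|\bar g\|_{L^p}^p&\lesssim1+n^\eps\sigma\cdot nR^{-d}\cdot\EE\Big[|\bar g|^{p-2}\big(n+\sqrt n\,(E^\omega_\pi Z^2)^{1/2}\big)\Big]\\
&\lesssim1+n^{2\eps}\,n^{3/2}R^{-d}\sigma^2\,\|\bar g\|_{L^p}^{p-2}.
\end{align*}
This proves the bound for fixed $z$. The function $g$ is Lipschitz with constant $Cn$, so a net of mesh $1/n$ gives the bound on the unit cube.
\end{proof}

We can now prove a quantitative ergodic theorem for the environment seen from the particle. Put
\[
\kappa_*=\max\Big\{\frac54-\frac d{2\alpha},\,0\Big\}.
\]
Condition \eqref{eq:dim} says exactly that $\kappa_*<\frac12$.

\begin{theorem}\label{thm:erg}
For every $M$-local field $f$ with $|f|\le1$ there is a constant $\bar f\in[-1,1]$ such that
\[
G_\lambda(f-\bar f)\prec n^{\kappa_*},\qquad\max_{k\le n}\Big|\sum_{i<k}\big(f(Y_i)-\bar f\big)\Big|\prec\sqrt n .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:fluct}(ii) it suffices to prove the first bound. Let $H(\kappa)$ be the statement that $G_\lambda(f-\bar f)\prec n^\kappa$ for some $\bar f\in[-1,1]$, uniformly over $M$, $V$ and $f$. The statement $H(1)$ is trivial. If $H(\kappa)$ holds with $\kappa<1$, then $\bar f$ is the limit of $\lambda\EE G_\lambda f(0)$ and does not depend on $\kappa$. Since $\prec$ absorbs factors $n^\eps$, the set of valid $\kappa\in[0,1]$ contains its infimum. It is thus enough to show that $H(\kappa)$ with $\kappa>\kappa_*$ implies $H(\kappa')$ for some $\kappa'<\kappa$.

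Assume $H(\kappa)$, and write $\chi_\lambda=G_\lambda(f-\bar f)$. As $\kappa>\kappa_*$, we can choose $\theta<1$ so close to $1$ that
\[
\kappa':=\max\Big\{\theta\kappa,\ \frac34+\Big(\kappa\vee\frac12\Big)-\frac{\theta d}{2\alpha}\Big\}<\kappa .
\]
Let $R=\lceil n^{\theta/\alpha}\rceil$. By Assumption~\ref{ass:noise} we have $j\ge\mu R^{-d}\1_{[0,R)^d}$, with $\mu=cR^{-\alpha}\le\frac12$. Note that $\mu\asymp n^{-\theta}$. We realize the jumps by independent coin flips: with probability $\mu$ a jump is drawn uniformly from $[0,R)^d$, and otherwise from the remaining law. Let $\tau\ge1$ be the index of the first uniform jump, so that $E\tau=1/\mu$.

\emph{Step 1: from averages to points.} The difference $\psi=\chi_\lambda-\chi_\mu$ solves $\psi=(1-\lambda)q\psi+(\mu-\lambda)q\chi_\mu$. Optional stopping gives
\begin{equation}\label{eq:dynkin}
\begin{aligned}
\chi_\lambda(x)={}&E^\omega_x\big[(1-\lambda)^\tau\chi_\lambda(Y_\tau)\big]+\chi_\mu(x)-E^\omega_x\big[(1-\lambda)^\tau\chi_\mu(Y_\tau)\big]\\
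&+(\mu-\lambda)\,E^\omega_x\sum_{k<\tau}(1-\lambda)^kq\chi_\mu(Y_k).
\end{aligned}
\end{equation}
The last term is at most a constant times $\mu E^\omega_x\sum_{k<\tau}|q\chi_\mu|(Y_k)=E^\omega_x|q\chi_\mu|(Y_{\tau-1})$. By $H(\kappa)$ and Lemma~\ref{lem:transfer}, the last three terms in \eqref{eq:dynkin} are $\prec\mu^{-\kappa}\lesssim n^{\theta\kappa}$.

The jump $J_\tau$ is uniform on $[0,R)^d$ and independent of $(\tau,X_{S_\tau-})$. So the first term equals $E^\omega_x[(1-\lambda)^\tau g(X_{S_\tau-})]$, where $g$ is the cube average of $\chi_\lambda$ from Proposition~\ref{prop:conc}. By that proposition and Lemma~\ref{lem:transfer}, replacing $g$ by $a_\lambda$ causes an error $\prec n^{\kappa'}$. Moreover
\[
|a_\lambda|\,E\big[1-(1-\lambda)^\tau\big]\le|a_\lambda|\,\lambda/\mu\prec n^{\kappa+\theta-1}\le n^{\theta\kappa}.
\]
Thus $\chi_\lambda-a_\lambda\prec n^{\kappa'}$. With $m_\lambda=\lambda\int_{[0,1)^d}\EE G_\lambda f\,dx\in[-1,1]$, this reads
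\begin{equation}\label{eq:improved}
G_\lambda(f-m_\lambda)\prec n^{\kappa'} .
\end{equation}

\emph{Step 2: the centering.} For $\lambda'\in[\lambda/2,\lambda]$ we have $G_{\lambda'}=G_\lambda+(\lambda-\lambda')G_{\lambda'}qG_\lambda$, and $\lambda'G_{\lambda'}q$ is the expectation at an independent geometric time. So \eqref{eq:improved} and Lemma~\ref{lem:transfer} give $G_{\lambda'}(f-m_\lambda)\prec n^{\kappa'}$. Averaging over $\omega$ and the unit cube, we find $|m_{\lambda'}-m_\lambda|\lesssim n^{\kappa'-1+\eps}$. As $\kappa'<1$, this is summable over dyadic $n$. Hence $m_\lambda$ has a limit $m_0$ as $\lambda\to0$, and $|m_\lambda-m_0|\lesssim n^{\kappa'-1+\eps}$. Together with \eqref{eq:improved} this is $H(\kappa')$, with the constant $m_0$.
\end{proof}

\begin{corollary}[The drift]\label{cor:drift}
Let $b(x)=E^\omega_xD_{S_1}$. There is $\bar b\in\R^d$, $|\bar b|\lesssim1$, such that $G_\lambda(b-\bar b)\prec n^{\kappa_*}$. With $v=\vartheta\bar b$, we have for all $T\ge2$, $p<\infty$, $\eps>0$ and $x\in\R^d$
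\begin{equation}\label{eq:drift}
\big\|\sup\nolimits_{t\le T}|D_t-vt|\big\|_{L^p(\bP_x)}\le CM^CT^{1/2+\eps}.
\end{equation}
\end{corollary}

\begin{proof}
Write $b=\sum_{i\ge0}b_i$, where $b_0(x)=E^\omega_x[D_{S_1};r_0<1]$ and $b_i(x)=E^\omega_x[D_{S_1};2^{i-1}\le r_0<2^i]$ for $i\ge1$. The field $b_i$ is $(M+2^i)$-local, and $\sup|b_i|\lesssim2^{-im}$ for every $m$ by \eqref{eq:moments}. We apply Theorem~\ref{thm:erg} to the components of $b_i/\sup|b_i|$, with $M+2^i$ in place of $M$. The constants grow polynomially in $2^i$, so we can sum over $i$. This proves the first claim. By Lemma~\ref{lem:fluct}(ii) it also gives $\max_{k\le n}|\sum_{i<k}(b(Y_i)-\bar b)|\prec\sqrt n$.

The process $D_{S_k}-vS_k-\sum_{i<k}(b(Y_i)-\bar b)$ is a martingale. By \eqref{eq:moments}, its increments have all moments $\lesssim1$, and so does the oscillation of $D_t-vt$ on each $[S_k,S_{k+1}]$. Hence $\sup_{t\le S_n}|D_t-vt|\prec\sqrt n$. For $n=\lceil2\vartheta T\rceil+2$ the event $S_n<T$ has exponentially small probability, and on it we use that the supremum in \eqref{eq:drift} has all moments $\lesssim T$.
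\end{proof}

\section{Homogenizing the Kolmogorov backward equation}\label{sec:hom}

We begin with the stable case. The main theorem is proved after its corollary.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\alpha\in(1,2)$, or let $d=2$ and $\alpha\in(1,\frac43)$. Let $V$ satisfy Assumption~\ref{ass:drift}. There is a deterministic $v\in\R^d$ such that for all $\eps>0$, $m\ge1$, $T\ge2$ and $x\in\R^d$,
\begin{equation}\label{eq:main}
\bP_x\Big(\sup_{t\le T}|X_t-x-L_t-vt|>T^{1/2+\eps}\Big)\le C_{\eps,m}\,T^{-m}.
\end{equation}
In particular, for every $x$ and almost every $\omega$, the law of
\[
\big(T^{-1/\alpha}(X_{Tt}-vTt)\big)_{t\ge0}
\]
under $P^\omega_x$ converges on the Skorokhod space to the law of $L$ as $T\to\infty$.
\end{theorem}

\begin{remark}
If $V$ and $-V(-\,\cdot)$ have the same law, then $D$ and $-D$ have the same law under $\bP_0$, and $v=0$. The law of the limit process does not depend on $V$ at all.
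\end{remark}

\begin{remark}[Rough regime]
The condition $\beta>(1-\alpha)/2$ is used only in Lemmas~\ref{lem:apriori} and~\ref{lem:constr}. Let $\beta\in(\frac{2-2\alpha}3,\frac{1-\alpha}2]$, and suppose that for every $\omega$ the mollifications of $V$ converge in the space of enhanced drifts of \cite{KP23}, with norms bounded by a deterministic constant. Then \cite[Lemma 3.7, Corollary 4.10 and Theorem 4.12]{KP23} provide the bound \eqref{eq:ubound} below, and \cite[Theorem 4.2]{KP22} provides the limit process. Under this hypothesis Theorem~\ref{thm:main} holds with the same proof, and no truncation is needed.
\end{remark}

For $\eta\in(0,1)$ consider the Kolmogorov backward equation with the rescaled drift,
\[
\big(\partial_t-\La+\eta^{1-\alpha}V(\cdot/\eta)\cdot\nabla\big)u^\eta=0,\qquad u^\eta(T,\cdot)=u^T .
\]
Its solution is understood as $u^\eta(t,x)=E^\omega_{x/\eta}\,u^T(\eta X_{\eta^{-\alpha}(T-t)})$.

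\begin{corollary}[Homogenization]\label{cor:hom}
In the setting of Theorem~\ref{thm:main}, let $u^T$ be bounded and Lipschitz. For all $p<\infty$ and $\eps>0$,
\[
\sup_{x\in\R^d}\Big\|\sup_{t\le T}\big|u^\eta(t,x)-P_{T-t}u^T\big(x+\eta^{1-\alpha}(T-t)v\big)\big|\Big\|_{L^p(\PP)}\le C\eta^{1-\frac\alpha2-\eps}.
\]
\end{corollary}

\begin{proof}
With $s=\eta^{-\alpha}(T-t)$ we have $\eta X_s=x+\eta L_s+\eta^{1-\alpha}(T-t)v+\eta(D_s-vs)$, and $\eta L_s$ has the law of $L_{T-t}$. By \eqref{eq:main} the last term is at most $C\eta^{1-\alpha/2-\eps}$ for all $t$, outside an event of annealed probability $O(\eta^m)$ for every $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:constr} we may apply Corollary~\ref{cor:drift} to $V^{A,\delta}$, with $M=CA^K$. The velocities are bounded uniformly in $\delta$, so they converge to some $v_A$ along a sequence $\delta\to0$. Let $\bP^A_x=\PP(d\omega)P^{A,\omega}_x$. Weak convergence and Fatou's lemma give
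\begin{equation}\label{eq:driftA}
\big\|\sup\nolimits_{t\le T}|D_t-v_At|\big\|_{L^p(\bP^A_x)}\le CA^CT^{1/2+\eps},\qquad C=C(p,\eps).
\end{equation}

We compare $v_A$ and $v_{2A}$. Let $T=A^k$, with $k$ fixed. By \eqref{eq:tv}, the laws $\bP^A_0$ and $\bP^{2A}_0$ are within total variation distance $1/4$ on $[0,T]$ for large $A$. We use \eqref{eq:driftA} with $p=1$ and $\eps=1/4$ for both laws. It follows that with positive probability $D_T$ is within $CA^CT^{3/4}$ of both $v_AT$ and $v_{2A}T$. Hence $|v_A-v_{2A}|\le CA^{C-k/4}$ for large $A$. As $k$ is arbitrary, $v_A$ converges to some $v$ along powers of two, and $|v_A-v|\le C_kA^{-k}$ for every $k$.

Now let $\eps$ and $m$ be given. Choose $p\ge2m/\eps$, and let $C$ be the constant in \eqref{eq:driftA} for $(p,\eps/4)$. Let $A$ be a power of two comparable to $T^{\eps/(4C)}$. By Markov's inequality,
\[
\bP^A_x\Big(\sup_{t\le T}|D_t-v_At|>\tfrac12T^{1/2+\eps}\Big)\le C'T^{-m}.
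\]
Since $A$ is a positive power of $T$, both $T|v_A-v|$ and the right-hand side of \eqref{eq:tv} are $O(T^{-m})$. This proves \eqref{eq:main}.

Choose $\eps<\frac1\alpha-\frac12$. The Borel--Cantelli lemma along dyadic $T$ shows that $T^{-1/\alpha}\sup_{t\le T}|D_t-vt|\to0$, $P^\omega_x$-almost surely for almost every $\omega$. The invariance principle follows from the scaling property of $L$.
\end{proof}

We turn to noises with finite variance. Here the drift contributes to the limit, and we need the finer bound $n^{\kappa_*}$ on the resolvent.

\begin{theorem}\label{thm:clt}
Let $d\ge4$, and let $L$ satisfy Assumption~\ref{ass:noise} with $2<\alpha<\frac{2d+4}5$. Let $V$ be a bounded field that is Lipschitz in $x$ and $M$-local for some $M$. There are a deterministic $v\in\R^d$ and a deterministic positive definite matrix $\Sigma$ with the following property. For every $x$ and almost every $\omega$, the law of
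\[
\big(T^{-1/2}(X_{Tt}-vTt)\big)_{t\ge0}
\]
under $P^\omega_x$ converges to that of a Brownian motion with covariance $\Sigma$ as $T\to\infty$.
\end{theorem}

\begin{proof}
After increasing $M$, the drift is $M$-admissible, and we let constants depend on $M$. The assumption on $\alpha$ implies \eqref{eq:dim} and $\kappa:=\kappa_*<1/\alpha$. Take $b,\bar b,v$ from Corollary~\ref{cor:drift}. For $\mu\le\frac12$ put $\chi_\mu=G_\mu(b-\bar b)$ and
\[
W_k=Y_k-x-vS_k,\qquad\xi_k=W_{k+1}-W_k+\chi_\mu(Y_{k+1})-\chi_\mu(Y_k)-\mu q\chi_\mu(Y_k).
\]
The conditional mean of $W_{k+1}-W_k$ is $b(Y_k)-\bar b$. So $\mathcal M^\mu_k=\sum_{i<k}\xi_i$ is a quenched martingale. Fix $p_0\in(2,\alpha)$. Then $\|\xi_0\|_{L^{p_0}(P^\omega_x)}\le C/\mu$.

\emph{Step 1: martingale approximation.} Let $n\ge1/\mu$ and $F=\mu q\chi_\mu$. Then $F\prec\mu^{1-\kappa}$. Moreover $\sum_{i<m}q^iF=\mu G_\mu q\sum_{i<m}q^i(b-\bar b)$. By Lemmas~\ref{lem:transfer} and~\ref{lem:fluct}(ii) we get $\sum_{i<m}q^iF\prec\min\{m\mu^{1-\kappa},m^\kappa\}$. Since $W_k-\mathcal M^\mu_k=\chi_\mu(x)-\chi_\mu(Y_k)+\sum_{i<k}F(Y_i)$, Lemma~\ref{lem:fluct}(i) gives
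\begin{equation}\label{eq:mart}
\max_{k\le n}|W_k-\mathcal M^\mu_k|\prec\sqrt n\,\mu^{1/2-\kappa}.
\end{equation}

\emph{Step 2: the bracket.} The field $Q_\mu(x)=E^\omega_x[\xi_0\otimes\xi_0]$ is the covariance matrix of $W_1+\chi_\mu(Y_1)$, and $|Q_\mu|\le C\mu^{-2}$. Change the environment outside $B(x,\ell)$, where $\ell\ge4M$, and keep the noise. We have $\chi_\mu(z)=E^\omega_zD_{S_{N+1}}-\bar b/\mu$, with $N$ geometric of parameter $\mu$, and $\|D_{S_{N+1}}\|_{L^2}\le C/\mu$. The path leaves $B(z,\ell/4)$ before $S_{N+1}$ with probability at most $C/(\mu\ell)$. So on $B(x,\ell/2)$ the function $\chi_\mu$ changes by at most $C\mu^{-2}\ell^{-1/2}$. The same bound holds for $W_1+\chi_\mu(Y_1)$, outside an event of probability $C/\ell$. By H\"older's inequality, $Q_\mu(x)$ changes by at most $C\mu^{-3}\ell^{-c}$, for some $c>0$.

Take $\ell=\mu^{-4/c}\vee4M$, and put a fixed value at all sites outside $B(x,\ell)$. This defines an $\ell$-local field within $C\mu$ of $Q_\mu$. Theorem~\ref{thm:erg}, with $\ell$ in place of $M$, yields a deterministic matrix $\Sigma_\mu\ge0$ such that
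\begin{equation}\label{eq:bracket}
\bE_x\max_{k\le n}\Big|\sum_{i<k}Q_\mu(Y_i)-k\Sigma_\mu\Big|\le C\mu n+C\mu^{-C}n^{3/4}\le C\mu n\qquad\text{for }n\ge\mu^{-K},
\end{equation}
where $K$ is a large fixed number.

\emph{Step 3: the limit covariance.} For a unit vector $e$ put $s_\mu=(e\cdot\Sigma_\mu e)^{1/2}$. By \eqref{eq:bracket}, $n^{-1}\bE_x|e\cdot\mathcal M^\mu_n|^2=s_\mu^2+O(\mu)$. Let $\mu'\in[\mu/2,\mu]$ and $n=\lceil(\mu/2)^{-K}\rceil$. Comparing both martingales with $W_n$ by \eqref{eq:mart}, we get $|s_\mu-s_{\mu'}|\le C\mu^{1/2-\kappa-\eps}$. Hence $\Sigma_\mu$ converges to a matrix $\Sigma_0$, and with $s_0=(e\cdot\Sigma_0e)^{1/2}$,
\begin{equation}\label{eq:srate}
|s_\mu-s_0|\le C\mu^{1/2-\kappa-\eps}.
\end{equation}

To see that $s_0>0$, let $H=\mu^{-\kappa-\eps}$ and $n=\lceil\mu^{-K}\rceil$. For small $\mu$ and each $k<n$, Lemma~\ref{lem:transfer} shows that $|\chi_\mu|\le H$ on $B(X_{S_{k+1}-},4H)$ with annealed probability at least $\frac12$. On this event condition on everything before the jump $J=J_{k+1}$. Then
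\[
e\cdot\xi_k=e\cdot J+e\cdot\chi_\mu(X_{S_{k+1}-}+J)+a
\]
for a constant $a$, say $a\ge0$. With probability at least $cH^{-\alpha}$ we have $e\cdot J\ge2H$ and $|J|\le4H$, and then $e\cdot\xi_k\ge H$. The case $a<0$ is symmetric. So $s_\mu^2+C\mu\ge cH^{2-\alpha}$. If $s_0=0$, then \eqref{eq:srate} gives $\mu^{(\kappa+\eps)(\alpha-2)}\le C\mu^{1-2(\kappa+\eps)}$ for all small $\mu$. This is false when $(\kappa+\eps)\alpha<1$.

\emph{Step 4: conclusion.} Let $n$ be dyadic and $\mu=n^{-1/K}$. By \eqref{eq:mart}, \eqref{eq:bracket} and \eqref{eq:srate}, the annealed expectations of
\[
n^{-1/2}\max_{k\le n}|W_k-\mathcal M^\mu_k|\qquad\text{and}\qquad n^{-1}\max_{k\le n}\Big|\sum_{i<k}Q_\mu(Y_i)-k\Sigma_0\Big|
\]
decay like a power of $n$. They are thus summable, and the quenched expectations tend to zero almost surely. The Lyapunov condition holds because $n^{1-p_0/2}\mu^{-p_0}\to0$ if $K$ is large enough. By the functional central limit theorem for martingale arrays \cite[Theorem VIII.3.33]{JS}, $(T^{-1/2}W_{\lfloor Tt\rfloor})_{t\ge0}$ converges under $P^\omega_x$ to a Brownian motion with covariance $\Sigma_0$, for almost every $\omega$. Finally $S_k/k\to1/\vartheta$. On $[S_k,S_{k+1})$ the process $X_t-x-vt$ differs from $W_k$ by at most $r_k+|v|(S_{k+1}-S_k)$, which has all moments. A time change gives the claim with $\Sigma=\vartheta\Sigma_0$.
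\end{proof}

\appendix
\section{Appendix}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
The function $u(t,x)=E_xD_t$ solves the Kolmogorov equation
\[
u(t)=\int_0^tP_{t-r}\big(V+V\cdot\nabla u(r)\big)\,dr .
\]
Choose $\eps>0$ with $s:=\alpha+\beta-\eps>1-\beta$, and let $U(t)=\sup_{r\le t}\|u(r)\|_s$. This is finite because $V$ is smooth. By \eqref{eq:besov}, $U(t)\le CAt^{\eps/\alpha}(1+U(t))$. So $U(t_0)\le1$ for $t_0=(2CA)^{-\alpha/\eps}$. Using \eqref{eq:besov} again,
\begin{equation}\label{eq:ubound}
\|u(t)\|_\infty\le CAt^{1+\beta/\alpha},\qquad t\le t_0 .
\end{equation}
Put $T_i=\sum_{l<2^i}u(2^{-i}t,X_{l2^{-i}t})$. Then $T_0=u(t,x)$, and $T_i\to D_t$ in $L^2$ because $V$ is bounded. As in Lemma~\ref{lem:fluct}, $T_{i+1}-T_i$ is a sum of $2^i$ martingale differences. Each is bounded by $CA(2^{-i}t)^{1+\beta/\alpha}$. Since $1+\beta/\alpha>\frac12$, Burkholder's inequality gives $\|D_t\|_{L^p}\le C_pAt^{1+\beta/\alpha}$ for $t\le t_0$. By the Markov property the same bound holds for all increments over a time $t\le t_0$. Kolmogorov's continuity criterion on $\lceil1/t_0\rceil$ intervals concludes the proof.
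\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:constr}]
The supports of the $\phi_z(\cdot-z)$ have bounded overlap, so $\|V^{A,\delta}\|_\beta\le CA$. The field $V^{A,\delta}$ is $(2\ell_0+1)$-local, and it is admissible by Lemma~\ref{lem:apriori}.

As $\delta\to0$ we have $V^{A,\delta}\to V^A$ in $\calC^{\beta'}$ for every $\beta'\in(\frac{1-\alpha}2,\beta)$. By \cite[Theorem 4.2]{KP22} and its proof, the laws of $X$ then converge weakly to the unique solution of the martingale problem for $V^A$. The laws of $D$ are tight in the space of continuous paths, by the increment bound in the previous proof. In any limit point $X=x+D+L$ with $D$ continuous. So $L$ is the symmetric sum of the jumps of $X$, and $D$ is a function of $X$. Hence the joint laws converge.

Suppose that $\|\phi_z\|_\beta\le A$ for all $|z-x|\le\rho+\ell_0+1$, where $\rho\ge1$. This fails with probability at most $C_p\rho^dA^{-p}$, for any $p$. For $A'\ge A$, the solutions for $V^{A,\delta}$ and $V^{A',\delta}$ then agree until they leave $B(x,\rho)$. By Lemma~\ref{lem:apriori} this happens before time $T$ with probability at most $CA^KT/\rho$. The total variation distance is lower semicontinuous under weak convergence, so
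\[
\EE\sup_{A'\ge A}\big\|P^{A,\omega}_x-P^{A',\omega}_x\big\|_{\mathrm{TV},[0,T]}\le C_p\rho^dA^{-p}+CA^KT/\rho .
\]
With $\rho=A^{K+m}$ and $p$ large this is at most $C_mTA^{-m}$. The almost sure convergence and \eqref{eq:tv} follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:osss}]
For $i\le\tau$ let $\omega^{(i)}$ be equal to $\tilde\omega$ on $\{y_1,\dots,y_i\}$ and to $\omega$ elsewhere. Given $\zeta$ and the values revealed so far, the unrevealed coordinates of $\omega$ are i.i.d.~with their original law. So $\omega^{(\tau)}$ has law $\PP$ and is independent of $Z$. Therefore
\[
|\Cov(Z,\Phi)|=\big|\EE\big[Z\big(\Phi(\omega^{(0)})-\Phi(\omega^{(\tau)})\big)\big]\big|\le\|Z\|_\infty\sum_{i\ge1}\EE\big[\1_{i\le\tau}\,|\Phi(\omega^{(i-1)})-\Phi(\omega^{(i)})|\big].
\]
The event $\{i\le\tau,\ y_i=y\}$ is determined by $\zeta$ and the first $i-1$ revealed values. Conditionally on these, the pair $(\omega^{(i-1)},\omega^{(i)})$ has the law of $(\omega,\omega^y)$. It remains to sum over $i$ and $y$.
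\end{proof}

\begin{thebibliography}{CCKW}
\small
\bibitem[ABM]{ABM} S.~Athreya, O.~Butkovsky, L.~Mytnik. Strong existence and uniqueness for stable stochastic differential equations with distributional drift. \emph{Ann. Probab.} 48 (2020).
\bibitem[BDKY]{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, A.~Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.} 43 (2015).
\bibitem[BSZ]{BSZ} E.~Bolthausen, A.-S.~Sznitman, O.~Zeitouni. Cut points and diffusive random walks in random environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003).
\bibitem[BK]{BK} J.~Bricmont, A.~Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} 142 (1991).
\bibitem[CC]{CC} G.~Cannizzaro, K.~Chouk. Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential. \emph{Ann. Probab.} 46 (2018).
\bibitem[Ch]{Ch} S.~Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields} 138 (2007).
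\bibitem[CCKW]{CCKW} X.~Chen, Z.-Q.~Chen, T.~Kumagai, J.~Wang. Quenched invariance principle for long range random walks in balanced random environments. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57 (2021).
\bibitem[CKW]{CKW} X.~Chen, T.~Kumagai, J.~Wang. Random conductance models with stable-like jumps: quenched invariance principle. \emph{Ann. Appl. Probab.} 31 (2021).
\bibitem[CWY]{CWY} X.~Chen, J.~Wang, K.~Yin. Stochastic homogenization of diffusions in turbulence driven by non-local symmetric L\'evy operators. arXiv:2602.17339.
\bibitem[CY]{CY} X.~Chen, K.~Yin. Stochastic homogenization of stable-like process with divergence free drift. arXiv:2505.15300.
\bibitem[DD]{DD} F.~Delarue, R.~Diel. Rough paths and 1d SDE with a time dependent distributional drift: application to polymers. \emph{Probab. Theory Related Fields} 165 (2016).
\bibitem[EKY]{EKY} L.~Erd\H{o}s, A.~Knowles, H.-T.~Yau. Averaging fluctuations in resolvents of random band matrices. \emph{Ann. Henri Poincar\'e} 14 (2013).
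\bibitem[Fo]{Fo} H.~C.~Fogedby. L\'evy flights in random environments. \emph{Phys. Rev. Lett.} 73 (1994).
\bibitem[Fr]{Fr} B.~Franke. A functional non-central limit theorem for jump-diffusions with periodic coefficients driven by stable L\'evy-noise. \emph{J. Theoret. Probab.} 20 (2007).
\bibitem[GO]{GO} A.~Gloria, F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).
\bibitem[JS]{JS} J.~Jacod, A.~N.~Shiryaev. \emph{Limit Theorems for Stochastic Processes}, 2nd ed. Springer, 2003.
\bibitem[KLO]{KLO} T.~Komorowski, C.~Landim, S.~Olla. \emph{Fluctuations in Markov Processes}. Springer, 2012.
\bibitem[KP22]{KP22} H.~Kremp, N.~Perkowski. Multidimensional SDE with distributional drift and L\'evy noise. \emph{Bernoulli} 28 (2022).
\bibitem[KP23a]{KP23} H.~Kremp, N.~Perkowski. Fractional Kolmogorov equations with singular paracontrolled terminal conditions. arXiv preprint, 2023.
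\bibitem[KP23b]{KPper} H.~Kremp, N.~Perkowski. Periodic homogenization for singular L\'evy SDEs. arXiv preprint, 2023.
\bibitem[MW]{MW} M.~Maxwell, M.~Woodroofe. Central limit theorems for additive functionals of Markov chains. \emph{Ann. Probab.} 28 (2000).
\bibitem[OSSS]{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm, R.~A.~Servedio. Every decision tree has an influential variable. \emph{Proc. 46th IEEE FOCS} (2005).
\bibitem[PUW]{PUW} M.~Peligrad, S.~Utev, W.~B.~Wu. A maximal $L_p$-inequality for stationary sequences and its applications. \emph{Proc. Amer. Math. Soc.} 135 (2007).
\bibitem[Sz]{Sz} A.-S.~Sznitman. On a class of transient random walks in random environment. \emph{Ann. Probab.} 29 (2001).
\bibitem[SZ]{SZ} A.-S.~Sznitman, O.~Zeitouni. An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.} 164 (2006).
\bibitem[Ze]{Ze} O.~Zeitouni. Random walks in random environments. \emph{J. Phys. A} 39 (2006).
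\end{thebibliography}

\end{document}
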